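\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Higher Todd Classes and the Cohomology of Covering Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a holomorphic analogue of the Novikov conjecture for all
groups: a holomorphic map of compact complex manifolds preserves the
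higher Todd genera if it induces an isomorphism on $H^*(-,\cO)$ of the
corresponding covers. Birational invariance is a special case. In
contrast to that case, the refinement to integral $K$-homology is
false. We give applications to aspherical manifolds and to finite
group actions.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a compact complex manifold, $\pi$ a countable group, and
$\rho:Y\to B\pi$ a continuous map, with associated $\pi$-cover
$\wt Y$. The higher Todd genera of $Y$ are the numbers
$\langle\rho^*\alpha\cup\Td(Y),[Y]\rangle$ for
$\alpha\in H^*(B\pi;\Q)$. Together they form the class
\[
\Td_\pi(Y)=\rho_*(\Td(Y)\cap[Y])\in H_*(B\pi;\Q).
\]
This is the Chern character of $\rho_*[Y]_K\in K_0(B\pi)$, where
$[Y]_K$ is the class of the Dolbeault operator.

Rosenberg \cite{Ro} conjectured that $\Td_\pi$ is a birational
invariant of smooth projective varieties, and deduced this from the
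strong Novikov conjecture. Block and Weinberger \cite{BW} proved it
for all groups, even in $K_0(B\pi)$. It also follows from work of
Brasselet, Sch\"urmann and Yokura \cite{BSY}. Later Hilsum \cite{Hi}
gave an analytic proof, and Bei and Piazza \cite{BP} treated
bimeromorphic maps of compact complex manifolds. Borisov and Libgober
\cite{BL} found a version for elliptic genera.

As Block and Weinberger explain, birational invariance has a local
cause: a modification $f:X\to Y$ satisfies $Rf_*\cO_X=\cO_Y$. It
therefore corresponds to the topological invariance of rational
Pontrjagin classes. The hypothesis of the Novikov conjecture is
global, since a homotopy equivalence is a map inducing isomorphisms on
$\pi_1$ and on the homology of universal covers. If we replace the
constant sheaf by $\cO$, we get a global statement about holomorphic
maps. Our main result is that it holds for every group.

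\begin{thm}\label{main}
Let $f:X\to Y$ be a holomorphic map of compact complex manifolds, of
any dimensions, and let $\rho:Y\to B\pi$ be continuous. Equip $X$ with
the map $\rho f$, and consider the induced map on sheaf cohomology
\[
\wt f^{\,*}:H^*(\wt Y,\cO)\longrightarrow H^*(\wt X,\cO).
\]
\begin{enumerate}
\item[(a)] If $\wt f^{\,*}$ is bijective, then
$\Td_\pi(X)=\Td_\pi(Y)$.
\item[(b)] If $\wt f^{\,*}$ has finite dimensional kernel and cokernel,
then $X$ and $Y$ have the same higher Todd genus for every
$\alpha\in H^{2k}(B\pi;\Z)$ with $k>0$.
\end{enumerate}
\end{thm}

Modifications satisfy the hypothesis of (a), by the Leray spectral
sequence and \cite[Cor.~1.14, Prop.~2.14]{Ue}. So (a) contains the
bimeromorphic invariance of the higher Todd genera.

There is one situation in which the hypothesis of (a) is really a
local one. Suppose that $\pi$ is torsion free and that $\wt Y$ is
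holomorphically convex, with Remmert reduction $\Sigma$. By Cartan's
Theorems A and B, the cone of $\cO_Y\to Rf_*\cO_X$ then has zero direct
image on $\Sigma/\pi$. Up to homotopy $\rho$ factors through this
space, so Riemann--Roch \cite{Le} gives equality even in $K_0(B\pi)$.
But covers of compact complex manifolds need have no nonconstant
holomorphic functions, and counterexamples to holomorphic convexity
have now been announced for universal covers of projective surfaces
\cite{OA}. Our method shows that the cohomology of the cover must
nevertheless often be large.

\begin{cor}\label{large}
Let $Y$ be a connected compact complex manifold of dimension $n>0$.
Suppose that some class in $H^{2n}(B\pi;\Z)$ is nonzero on
$\rho_*[Y]$, as happens when $Y$ is aspherical and $\wt Y$ is its
universal cover. Then $H^*(\wt Y,\cV)$ is infinite dimensional for
every nonzero holomorphic vector bundle $\cV$ on $Y$.
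\end{cor}

One would like the conclusion of (a) to hold in $K_0(B\pi)$, as it does
for birational maps. For higher signatures, lens spaces show that the
integral statement fails when $\pi$ has torsion. It fails here too.

\begin{thm}\label{torsion}
There is a holomorphic map $f:X\to Y$ of compact complex fourfolds
which induces isomorphisms on $\pi_1=\pi=\Z\times\Z/14$ and on
$H^*(-,\cO)$ of the universal covers, but for which
$(\rho f)_*[X]_K\ne\rho_*[Y]_K$ in $K_0(B\pi)$. Here $\rho$ classifies
the universal cover of $Y$.
\end{thm}

The example is built from a non-K\"ahler surface. We do not settle the
integral question for projective manifolds, nor for arbitrary torsion
free groups.

The idea behind Theorem \ref{main} is to avoid completing the group
ring. Connes and Moscovici \cite{CM} defined an index over the
algebraic group ring with smoothing coefficients, and paired it with
all group cocycles; see \cite{Yu,CT} for the related injectivity
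theorem. The difficulty in the Novikov conjecture is to get homotopy
invariance at that level. We show that exactness of an elliptic complex
on the cover, with no estimates assumed, produces an equivariant
contraction of finite propagation. This kills the uncompleted index,
because the Dolbeault operator, unlike the signature operator, is
graded by the parity of the degree.

Section 2 proves Theorem \ref{main} and Corollary \ref{large}, and
Section 3 constructs the example. The last section gives a higher
Lefschetz formula of the kind proposed in \cite{BW}, with no Novikov
hypothesis on the group.

\section{Exact complexes and higher indices}

An elliptic operator $D$ on a closed manifold $M$ with a map
$\rho:M\to B\pi$ has a class
\[
h(D)=\rho_*\ch[D]\in H_{2*}(B\pi;\Q).
\]
For an elliptic complex $(E,d)$ of first order differential operators,
in degrees $\ge0$, put $h(E)=h(d+d^*)$, where $d+d^*$ goes from even to
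odd degrees. For the Dolbeault complex of a holomorphic bundle $\cV$
this is $\rho_*(\ch(\cV)\Td(M)\cap[M])$. We shall prove the following.

\begin{thm}\label{elliptic}
For $a=1,2$, let $E_a$ be such an elliptic complex on $M_a\to B\pi$,
and let $\cE_a=C^\infty(\wt M_a,E_a)$, with its Fr\'echet topology. Let
$\Phi:\cE_1\to\cE_2$ be a continuous $\pi$-equivariant chain map.
\begin{enumerate}
\item[(a)] If $\Phi$ is bijective on cohomology, then $h(E_1)=h(E_2)$.
\item[(b)] If $\Phi$ has finite dimensional kernel and cokernel on
cohomology, then $\langle\alpha,h(E_1)-h(E_2)\rangle=0$ for all
$\alpha\in H^{2k}(B\pi;\Z)$, $k>0$.
\end{enumerate}
\end{thm}

Theorem \ref{main} is the case where $\Phi$ is the pullback of
$(0,*)$-forms. Corollary \ref{large} follows from (b) with $E_1=0$,
since the top component of $\ch(\cV)\Td(Y)\cap[Y]$ is
$\operatorname{rank}(\cV)[Y]$. Using $(p,*)$-forms, we also see that a
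holomorphic map inducing isomorphisms on all Dolbeault groups of the
covers preserves the higher $\chi_y$-genera. This answers the Dolbeault
version of the third problem in \cite{BW}.

Let us first set up an algebra of operators large enough to contain
$\Phi$. Put $M=M_1\sqcup M_2$, let $E$ be the total bundle on $M$, and
let $\cE=C^\infty(\wt M,E)=\cE_1\oplus\cE_2$. Write $\cA$ for the
algebra of continuous equivariant endomorphisms of $\cE$. As in
\cite[\S5]{CM}, choose an open cover $U_1,\dots,U_r$ of $M$, sections
$s_i:U_i\to\wt M$, and functions $\chi_i\in C_c^\infty(U_i)$ with
$\sum\chi_i^2=1$. Set $V=C^\infty(M,E)^r$ and let $V^\pi$ be the
product of copies of $V$ indexed by $\pi$. The formulae
\[
(ju)(\gamma)=(\chi_i\cdot(\gamma s_i)^*u)_i,\qquad
j'v=\sum_{i,\gamma}(\gamma s_i)_*(\chi_i\,v(\gamma)_i)
\]
define continuous equivariant maps $j:\cE\to V^\pi$ and
$j':V^\pi\to\cE$ with $j'j=1$.

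Continuous equivariant maps into $V^\pi$ correspond to continuous maps
into $V$, by evaluation at $1\in\pi$. Since $V$ has a continuous norm,
a continuous linear map $V^\pi\to V$ depends on only finitely many
coordinates. So a continuous equivariant endomorphism of $V^\pi$ is
given by a finite sum
$(Tv)(\gamma)=\sum_gT_g\,v(\gamma g)$, with $T_g$ in the algebra $L(V)$
of continuous operators. Thus $T\mapsto jTj'$ embeds $\cA$ in the
\emph{algebraic} group ring $L(V)[\pi]$.

Call a linear map of Fr\'echet spaces \emph{bounded} if it takes some
neighborhood of $0$ to a bounded set. Let $\cN\subset\cA$ be the ideal
of elements whose coefficients in $L(V)$ are bounded, and
$\cF\subset\cN$ the ideal of those whose coefficients have finite rank.
The ideal $\cN$ contains the equivariant smoothing operators with
cocompactly supported kernels. We write $\equiv$ for congruence modulo
$\cN$.

For $T\in\cA$ let $T^\flat:\cE\to V$ be $jT$ evaluated at $1$. For
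continuous $t:\cE\to V$ let $t^\sharp\in\cA$ be the corresponding map
to $V^\pi$ followed by $j'$. Then
\[
(T^\flat)^\sharp=T,\qquad (tT)^\sharp=t^\sharp T.
\]
The operation $\flat$ takes $\cN$ to bounded maps and $\cF$ to maps of
finite rank, and $\sharp$ takes such maps back into $\cN$ and $\cF$.

A bounded operator $b$ on $V$ extends to a continuous map from the
Sobolev space $H^s$ to $V$ for all large $s$. It is therefore of trace
class as a map $H^s\to H^{s'}$ for every $s'$. Any $a\in L(V)$ extends
to a map $H^{s'}\to H^s$ for large $s'$. By cyclicity of the Hilbert
space trace, $\Tr(b)$ is independent of large $s$, and
$\Tr(ab)=\Tr(ba)$.

Now let $c:\pi^{2k+1}\to\C$ be an alternating, left invariant cocycle.
Its cup product with this trace is the cyclic cocycle
\[
\tau_c(b^0,\dots,b^{2k})=\sum_{g_0\cdots g_{2k}=1}
\Tr(b^0_{g_0}\cdots b^{2k}_{g_{2k}})\,
c(1,g_0,g_0g_1,\dots,g_0\cdots g_{2k-1}).
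\]
It defines a homomorphism $\tau_c:K_0(\cN)\to\C$.

A map $T$ between the images of two idempotents of $\cA$, given by an
element of $\cA$ and invertible modulo $\cN$, has an index
$\Ind T\in K_0(\cA,\cN)=K_0(\cN)$. The index depends only on $T$ modulo
$\cN$, vanishes on isomorphisms, and is additive under composition and
direct sum. Hence it is also additive for block triangular maps whose
diagonal blocks are invertible modulo $\cN$. If $T$ is invertible
modulo $\cF$, its index comes from $K_0(\cF)$.

The lift of an elliptic differential operator is invertible modulo
$\cN$, because a parametrix supported near the diagonal lifts. Its
index is the image of the one defined in \cite{CM} by smoothing
operators. We can therefore quote:

\begin{thm}[Connes--Moscovici {\cite[Theorem 5.4]{CM}}]\label{cm}
There are nonzero constants $\kappa_k$, depending only on $k$, such
that for every countable group $\pi$, every cocycle $c$ as above, and
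every elliptic differential operator $D$ on a closed manifold over
$B\pi$, the lift $\wt D$ satisfies
\[
\tau_c(\Ind\wt D)=\kappa_k\langle[c],h(D)\rangle .
\]
\end{thm}

By a \emph{complex} we shall mean a finite complex $(C,d)$ whose terms
are the images of orthogonal idempotents of $\cA$, with $d\in\cA$. A
\emph{parametrix} for it is a map $q\in\cA$ of degree $-1$ with
$dq+qd\equiv1$ on $C$. The next lemma is the computation familiar from
the definition of Whitehead torsion.

\begin{lem}\label{index}
If $q$ is a parametrix, then $d+q:C^{\rm ev}\to C^{\rm odd}$ is
invertible modulo $\cN$, and its index $\Ind C$ does not depend on $q$.
The index of $d+q:C^{\rm odd}\to C^{\rm ev}$ is $-\Ind C$.
\end{lem}

\begin{proof}
We have $(d+q)^2\equiv1+q^2$, which is invertible because $q$ is
nilpotent. Let $q'$ be another parametrix. The product
$(d+q')(1+q'q)(d+q)$ has no component of positive degree. Its component
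of degree zero is
\[
dq+q'd+dq'qd\equiv dq+q'd+(qd-q'd)\equiv1 .
\]
So the product is congruent to an isomorphism. Since $1+q'q$ is an
isomorphism, the index of $d+q$ on $C^{\rm ev}$ is minus that of $d+q'$
on $C^{\rm odd}$, for any $q$ and $q'$.
\end{proof}

The following proposition is the main step. Its use of nuclearity is in
the tradition of the finiteness theorems for coherent cohomology, as in
\cite{KV}.

\begin{prop}\label{contract}
Let $C$ be a complex which has a parametrix. If $H^*(C)$ is finite
dimensional, there is a parametrix with $1-dq-qd\in\cF$. If $H^*(C)=0$,
there is one with $dq+qd=1$.
\end{prop}

\begin{proof}
Let $B^i\subset Z^i\subset C^i$ be the coboundaries and cocycles. The
space $B^i$ is a continuous image of a Fr\'echet space and has finite
codimension in $Z^i$. By the open mapping theorem it is closed, and
$d:C^{i-1}\to B^i$ is open.

Start with any parametrix $q$. The remainder $R=1-dq-qd$ lies in $\cN$
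and commutes with $d$. Suppose that its components $R_l$ lie in $\cF$
for $l<i$, and consider the bounded map $t=R_i^\flat:C^i\to V$. Since
$td=(dR_{i-1})^\flat$, the map $t$ has finite rank on $B^i$, hence on
$Z^i$. By Hahn--Banach, $t|_{Z^i}$ extends to a continuous map
$t_0:C^i\to V$ of finite rank. Then $t-t_0$ vanishes on $Z^i$, so
\[
t=t_0+t_1d
\]
for some $t_1:B^{i+1}\to V$. This map is bounded, because $d$ is open.

The space $B^{i+1}$ is nuclear, being a subspace of the nuclear space
$\cE$. A bounded map from it to $V$ factors through a Banach space, and
is therefore nuclear \cite[Chapter 50]{Tr}. That is,
\[
t_1(u)=\sum_n\lambda_n\ell_n(u)v_n,
\]
where $\sum|\lambda_n|<\infty$, the functionals $\ell_n$ are
equicontinuous, and the $v_n$ form a bounded set. By Hahn--Banach the
$\ell_n$ extend to an equicontinuous family on $C^{i+1}$. So $t_1$
extends to a bounded map on $C^{i+1}$.

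Extend $t_0$ and $t_1$ by zero to $\cE$. Let $P_i\in\cA$ be the
projection onto $C^i$, and put $q_1=P_it_1^\sharp\in\cN$, a map from
$C^{i+1}$ to $C^i$. Then $R_i=P_it_0^\sharp+q_1d$. Replacing $q$ by the
parametrix $q+q_1$ leaves $R_l$ unchanged for $l<i$, and replaces $R_i$
by $P_it_0^\sharp\in\cF$. Induction on $i$ proves the first assertion.

If $C$ is exact and $R_{i-1}=0$, then $t$ vanishes on $Z^i=B^i$ and we
can take $t_0=0$. The same induction gives $R=0$.
\end{proof}

For part (b) we must also dispose of $K_0(\cF)$. We adapt to higher
degrees the reduction modulo $p$ which Zalesskii \cite{Za} used for
traces of idempotents.

\begin{lem}\label{modp}
If $k>0$ and $c$ takes integer values, then $\tau_c$ vanishes on the
image of $K_0(\cF)$.
\end{lem}

\begin{proof}
The finite rank operators on $V$ form a directed union of matrix
algebras, on each of which $\Tr$ is the usual trace. So it suffices to
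show that $a=\tau_c(e,\dots,e)$ is zero for an idempotent
$e=\sum e_gg\in M_n(\C)[\pi]$. Let $\mathcal R\subset\C$ be the ring
generated by the finitely many entries of the $e_g$. It contains $a$.

Let $\partial$ be the antiderivation of the exterior algebra on the
free abelian group $\Z[\pi]$ with $\partial x=1$ for $x\in\pi$. We view
$c$ as a linear form on $\bigwedge^{2k+1}\Z[\pi]$ which vanishes on the
image of $\partial$. Take a prime $p>2k$ which is not the order of any
element in the support of $e$. For $\mathbf g=(g_0,\dots,g_{p-1})$ with
product $1$, put $x_i=g_0\cdots g_{i-1}$, so that $x_0=x_p=1$, and set
\[
w(\mathbf g)=\Tr(e_{g_0}\cdots e_{g_{p-1}}),\qquad
\omega=\sum_{i=0}^{p-1}x_i\wedge x_{i+1},\qquad
\Psi(\mathbf g)=c(x_0\wedge\omega^k)\in\Z.
\]
Since $\partial\omega=0$, we have
$\partial(x_0\wedge x_1\wedge\omega^k)=(x_1-x_0)\wedge\omega^k$. Thus
$\Psi(\mathbf g)=c(x_1\wedge\omega^k)$. By the invariance of $c$, this
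says that $\Psi$ is unchanged by cyclic permutation of $\mathbf g$. So
is $w$. The only fixed sequence on which $w$ can be nonzero is
$(1,\dots,1)$, and there $\Psi=0$. All other orbits that contribute
have $p$ elements. Hence
\[
\sum_{\mathbf g}w(\mathbf g)\Psi(\mathbf g)\in p\mathcal R .
\]

On the other hand, $x_0\wedge\omega^k$ is $k!$ times a sum over the
$\binom{p-k-1}{k}$ ways of choosing $k$ disjoint pairs of consecutive
integers in $\{1,\dots,p-1\}$. Each term has the form
$x_0\wedge x_{i_1}\wedge\dots\wedge x_{i_{2k}}$ with
$0<i_1<\dots<i_{2k}<p$, and contributes
\[
\tau_c(e^{i_1},e^{i_2-i_1},\dots,e^{p-i_{2k}})=a
\]
to the sum over $\mathbf g$. So $(p-k-1)\cdots(p-2k)\,a\in p\mathcal R$,
and therefore $a\in p\mathcal R$. If $a\ne0$, almost every prime is then
invertible in $\mathcal R[1/a]$. This is impossible in a finitely
generated domain of characteristic zero.
\end{proof}

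\begin{proof}[Proof of Theorem \ref{elliptic}]
First consider one of the complexes $\cE_a$. Let $\Delta=dd^*+d^*d$,
and let $\Delta'$ be an inverse of $\Delta$ modulo $\cN$, of degree
zero. It commutes with $d$ and $d^*$ modulo $\cN$, so $q_a=d^*\Delta'$
is a parametrix. Let $U$ act as $\Delta^l$ in degrees $2l$ and $2l+1$.
In even degrees we have
\[
(d+q_a)U\equiv U(d+d^*).
\]
In each degree $\Delta$ has positive definite symbol, so $h(\Delta)=0$.
Theorem \ref{cm} now gives
$\tau_c(\Ind\cE_a)=\kappa_k\langle[c],h(E_a)\rangle$.

Let $C$ be the mapping cone of $\Phi$, with
$C^i=\cE_1^{i+1}\oplus\cE_2^i$, and put
\[
d=\begin{pmatrix}-d_1&0\\ \Phi&d_2\end{pmatrix},\qquad
q=\begin{pmatrix}-q_1&0\\ q_2\Phi q_1&q_2\end{pmatrix}.
\]
The lower left entry of $dq+qd$ is
\[
(d_2q_2-1)\Phi q_1+q_2\Phi(1-q_1d_1)\equiv q_2(\Phi d_1-d_2\Phi)q_1=0 .
\]
So $q$ is a parametrix. As $d+q$ is triangular,
$\Ind C=\Ind\cE_2-\Ind\cE_1$, and
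\begin{equation}\label{difference}
\tau_c(\Ind C)=\kappa_k\langle[c],h(E_2)-h(E_1)\rangle .
\end{equation}

By Lemma \ref{index} we may instead compute $\Ind C$ with the
parametrix $q'$ of Proposition \ref{contract}. In case (a), $C$ is
exact, so $(d+q')^2=1+q'^2$ is invertible and $\Ind C=0$. Every
rational cohomology class has an alternating representative, so (a)
follows from \eqref{difference}.

In case (b), $d+q'$ is invertible modulo $\cF$, so $\Ind C$ comes from
$K_0(\cF)$. Antisymmetrizing a representative of $\alpha$ gives an
alternating integer valued cocycle whose rational class is
$(2k+1)!\,\alpha$. Now (b) follows from \eqref{difference} and Lemma
\ref{modp}.
\end{proof}

\section{Torsion and Inoue surfaces}

We now prove Theorem \ref{torsion}. The example comes from a
self-covering of an Inoue surface \cite{In}, written as a solvmanifold
as in \cite{Wa}. Such self-coverings were studied by Fujimoto and
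Nakayama \cite{FN}. Passing to the symmetric square will turn ours into
an isomorphism on $\pi_1$.

Let $\mathsf H=\R^2\times\R$ be the Heisenberg group with product
\[
(v,z)(v',z')=(v+v',\,z+z'+7\det(v,v')),
\]
and let $\Lambda$ be its lattice of integer points. Put
$N=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and let
$t\in\R$ act by $(v,z)\mapsto(N^tv,z)$. Set
\[
\mathsf G=\mathsf H\rtimes\R,\qquad\Gamma=\Lambda\rtimes\Z,\qquad
S=\Gamma\backslash\mathsf G .
\]
The left invariant vector fields on $\mathsf G$ have a basis $P,Q,Z,T$,
with $P,Q,Z$ tangent to $\mathsf H$, $Z$ central, and
\[
[T,P]=P,\qquad[T,Q]=-Q,\qquad[P,Q]=Z.
\]
The fields $A_1=P-iZ$ and $A_2=T+iQ$ satisfy $[A_2,A_1]=A_1$. Declaring
them to be of type $(0,1)$ makes $S$ a compact complex surface. Its
tangent bundle is trivial as a smooth complex bundle.

The commutator subgroup of $\Lambda$ is $0\times14\Z$, and $N-1$ is
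invertible over $\Z$. It follows that
\[
\pi:=H_1(S;\Z)=\Z\times\Z/14,
\]
with generators $(v,z,t)=(0,0,1)$ and $(0,1,0)$. Let $u:S\to B\pi$
classify the cover $\wt S=[\Gamma,\Gamma]\backslash\mathsf G$.

The automorphism $\psi(v,z,t)=(3v,9z,t)$ of $\mathsf G$ maps $\Gamma$
into itself. The map
\[
\phi(x)=\psi(x)\exp(-(\log3)T)
\]
takes $A_1$ to $9A_1$ and $A_2$ to $A_2$. So it induces holomorphic
self-maps of $S$ and $\wt S$. On $\pi$ it induces the automorphism
$\beta(m,n)=(m,9n)$.

The fibers of $t:\wt S\to\R$ are compact orbits of $\mathsf H$. Write
forms in the left invariant coframe, and let $\Pi$ average their
coefficients over these fibers. On functions $\Pi$ commutes with right
translations. Hence it is a projection of the Dolbeault complex of
$\wt S$, and it commutes with $\pi$.

\begin{lem}\label{average}
There is a continuous $\pi$-equivariant chain homotopy from the identity
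to $\Pi$.
\end{lem}

\begin{proof}
We claim that $A_1$ is bijective on the smooth functions killed by
$\Pi$. The flow of $Z$ on $\wt S$ is a circle action. Expand such a
function as $g=\sum g_\mu$ with $Zg_\mu=i\mu g_\mu$, where $\mu$ runs
over a discrete subgroup of $\R$. On the $\mu$-component $A_1=P+\mu$.
For $\pm\mu>0$ its inverse is
\[
g_\mu\longmapsto\pm\int_0^\infty e^{-|\mu|s}g_\mu(x\exp(\mp sP))\,ds .
\]
The flow of $P$ preserves $t$, and $\operatorname{Ad}\exp(sP)$ is
polynomial in $s$. So these inverses are continuous in each $C^l$ norm
on each set $|t|\le t_0$, uniformly in $\mu\ne0$. The $g_\mu$ decay
rapidly in these norms, so the resulting series converges.

The component $g_0$ is a function on $(\R^2/\Z^2)\times\R$ with mean
zero on each torus. On such functions $A_1$ is differentiation along an
eigenvector $v_0$ of $N$, multiplied by a positive smooth function of
$t$. The slope of $v_0$ is a quadratic irrational, so
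$|m\cdot v_0|\ge\epsilon/|m|$ for some $\epsilon>0$ and all nonzero
$m\in\Z^2$. Fourier series therefore invert $A_1$ here too. This proves
the claim. The inverse is continuous and commutes with $\pi$.

In our coframe the Dolbeault differentials are
\[
g\mapsto(A_1g,A_2g),\qquad(g_1,g_2)\mapsto A_1g_2-(A_2-1)g_1 .
\]
Since $A_1A_2=(A_2-1)A_1$, the maps $(g_1,g_2)\mapsto A_1^{-1}g_1$ in
degree one and $g\mapsto(0,A_1^{-1}g)$ in degree two contract
$\ker\Pi$.
\end{proof}

\begin{lem}\label{essential}
The class $u_*[S]$ is nonzero in $H_4(B\pi;\Z[\frac12])=\Z/7$.
\end{lem}

\begin{proof}
The homomorphisms $t$ and $z\bmod7$ on $\Gamma$ define classes
$\theta\in H^1(S;\Z)$ and $a\in H^1(S;\Z/7)$, both pulled back from
$B\pi$. The first is dual to $L=\Lambda\backslash\mathsf H$. The
$7$-primary torsion of $H_1(L;\Z)$ is $\Z/7$, and $a$ is injective on
it. So $a|_L$ has no integral lift, and its integral Bockstein
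$\delta a$ is Poincar\'e dual in $L$ to a generator of this $\Z/7$.
Hence
\[
\langle\theta\cup a\cup\delta a,[S]\rangle
=\pm\langle a\cup\delta a,[L]\rangle\ne0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
Let $Y'$ be the blow up of $S\times S$ along the diagonal, and let $Y$
be its quotient by the interchange of factors. Then $Y$ is smooth. The
map $\sigma:Y\to S^{(2)}$ to the symmetric square induces an
isomorphism $\pi_1(Y)\cong\pi_1(S^{(2)})=\pi$; see \cite[\S6]{Be}. Also
$R\sigma_*\cO=\cO$, since quotient singularities are rational
\cite{Bu}. Taking $B\pi$ to be an abelian topological group, we may let
$\rho$ be $\sigma$ followed by $\{s,s'\}\mapsto u(s)+u(s')$.

The finite surjective map $\phi^{(2)}$ of $S^{(2)}$ induces a
meromorphic self-map of $Y$. Resolving its graph gives a compact
complex manifold $X$, a modification $m:X\to Y$, and a holomorphic map
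$f:X\to Y$ with
\begin{equation}\label{square}
\sigma f=\phi^{(2)}\sigma m .
\end{equation}
On fundamental groups $f_*=\beta m_*$, which is an isomorphism.

The universal cover of $S^{(2)}$ is the quotient, by the interchange,
of $W=(\wt S\times\wt S)/\pi$, where $\gamma$ acts as
$(\gamma,\gamma^{-1})$. The Dolbeault complex of $\wt S\times\wt S$ is
the completed tensor square of that of $\wt S$. By Lemma \ref{average}
its identity is $(\pi\times\pi)$-equivariantly homotopic to
$\Pi\otimes\Pi$. Hence $H^*(W,\cO)$ is computed by the forms on $W$
whose coefficients depend only on $(t_1,t_2)$. On these,
$\phi\times\phi$ acts by translating the variables and rescaling the
coframe, so it acts bijectively. Taking invariants under the interchange
and using \eqref{square}, we conclude that $\wt f^{\,*}$ is an
isomorphism.

It remains to compare the $K$-homology classes, and we invert $2$
throughout. We use the Riemann--Roch theorem of Levy \cite{Le}: there
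is a map from the Grothendieck group of coherent sheaves to
$K$-homology which commutes with proper direct images and sends a bundle
$\cV$ on a compact complex manifold $M$ to $\cV\cap[M]_K$. Put
\[
x=u_*[S]_K,\qquad y=\rho_*[Y]_K .
\]
Since $m_*[X]_K=[Y]_K$, we have $(\rho f)_*[X]_K=\beta_*y$. We must
show that $\beta_*y\ne y$.

The double cover $b:Y'\to Y$ is branched along
$i:D=\mathbb P(TS)\hookrightarrow Y$. We have
$b_*\cO_{Y'}=\cO_Y\oplus\ell$, where $\ell^2=\cO(-D)$ and
$\ell|_D=\cO(1)$. Therefore $b_*[Y']_K=(1+\ell)\cap[Y]_K$ and
$i_*[D]_K=(1-\ell^2)\cap[Y]_K$. The class $1+\ell$ has rank two, so it
is invertible, and
\begin{equation}\label{two}
2[Y]_K=b_*[Y']_K+i_*\bigl((1+\ell)^{-1}\cap[D]_K\bigr).
\end{equation}

The first term maps to the Pontrjagin square of $x$ in $K_0(B\pi)$.
Now $K_0(B\Z/14)=\Z$ and $\chi(S,\cO)=0$, so $x=[S^1]\times x'$ with
$x'\in K_1(B\Z/14)$. The Pontrjagin square of $[S^1]$ lies in
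$\wt K_0(S^1)=0$. So the first term contributes nothing.

As $TS$ is smoothly trivial, $D$ is $S\times\mathbb P^1$ as an almost
complex manifold, up to homotopy, and $\ell$ comes from $\mathbb P^1$.
On $\mathbb P^1$ the class $(1+\ell)^{-1}=\frac12-\frac14(\ell-1)$ has
Euler characteristic $\frac14$. The map $\rho i$ is the projection to
$S$ followed by $2u$. So \eqref{two} gives
\[
y=\tfrac18\,\mathbf 2_*x,
\]
where $\mathbf 2$ is the doubling endomorphism of $\pi$.

The Atiyah--Hirzebruch spectral sequence for $S^1\times B\Z/14$
collapses. The class $x$ lies in filtration $4$, with leading term
$u_*[S]$ in
\[
H_4(B\pi;\Z[\tfrac12])=H_1(S^1)\otimes H_3(B\Z/7)=\Z/7 .
\]
Multiplication by $n$ on $\Z/7$ acts on $H_3$ by $n^2$. So on this
group $\mathbf 2$ acts by $8$ and $\beta$ acts by $81$. The leading
term of $\beta_*y-y$ is thus $80\,u_*[S]$, which is nonzero by Lemma
\ref{essential}.
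\end{proof}

This example also shows that the hypothesis of Theorem \ref{main} goes
beyond the local situations of the introduction. The map $f$ has degree
$81^2$, and the computation above shows that every holomorphic function
on the noncompact manifold $\wt Y$ is constant.

\section{Applications to Group Actions}

Block and Weinberger considered a cyclic group acting on a compact
K\"ahler manifold, trivially on the unreduced holomorphic $L^2$
cohomology of the universal cover. Assuming the analytic Novikov
conjecture, they expressed the higher Todd genera in terms of the fixed
set. With ordinary sheaf cohomology in place of $L^2$ cohomology, we
can dispense with that conjecture.

Let a finite group $G$ act effectively and holomorphically on a
connected compact complex manifold $M$, and let $\rho:M\to B\pi$ be
$G$-invariant. The action then lifts to $\wt M$ and commutes with
$\pi$. For $g\in G$, split the normal bundle of $M^g$ into eigenbundles
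$\nu_\lambda$ with Chern roots $x_{\lambda,j}$, and put
\[
\mathcal L(g)=\rho_*\Bigl(\Td(M^g)\prod_{\lambda,j}
(1-\lambda^{-1}e^{-x_{\lambda,j}})^{-1}\cap[M^g]\Bigr)
\in H_*(B\pi;\C).
\]
In particular $\mathcal L(1)=\Td_\pi(M)$.

\begin{thm}\label{actions}
Suppose that $G$ acts trivially on $H^*(\wt M,\cO)$.
\begin{enumerate}
\item[(a)] Every resolution $Y$ of $M/G$ has $\Td_\pi(Y)=\Td_\pi(M)$.
\item[(b)] If $G\ne1$ acts freely, then $\Td_\pi(M)=0$.
\item[(c)] If $M$ is projective and $G$ is cyclic, then $\Td_\pi(M)$ is
the average of $\mathcal L(g)$ over the generators $g$ of $G$.
\end{enumerate}
\end{thm}

\begin{proof}
Since $M/G$ has rational singularities,
\[
H^*(\wt Y,\cO)=H^*(\wt M/G,\cO)=H^*(\wt M,\cO)^G=H^*(\wt M,\cO).
\]
Let $X$ resolve the graph of $M\dashrightarrow Y$. Then $X\to M$ is a
modification, so Theorem \ref{main}(a) applies to both $X\to M$ and
$X\to Y$. This proves (a). For a free action we may take $Y=M/G$. Then
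also $\Td_\pi(M)=|G|\Td_\pi(Y)$, which gives (b).

Suppose $M$ is projective. By Riemann--Roch, $\Td(Y)\cap[Y]$ maps to the
Baum--Fulton--MacPherson Todd class of $M/G$. The theorem of
Baum--Fulton--Quart and Moonen \cite{BFQ,Mo} identifies that class with
the average over $G$ of the fixed point classes appearing in
$\mathcal L(g)$; see also \cite[Theorem 1.1]{CMSS} at $y=0$. Applying
(a) to each subgroup $H\subset G$, we get
\[
\sum_{g\in H}\bigl(\mathcal L(g)-\mathcal L(1)\bigr)=0 .
\]
For cyclic $H$, induction on $|H|$ shows that the sum over the
generators of $H$ vanishes as well. This is (c).
\end{proof}

Part (b) is false integrally. In Section 3, the central element
$(0,\frac{14}3,0)$ generates an action of $\Z/3$ on $\wt S$ which
commutes with $\pi$ and is free on $S$. By Lemma \ref{average} it is
trivial on $H^*(\wt S,\cO)$. Yet $u_*[S]_K\ne0$, since its leading term
is $u_*[S]$. This is the phenomenon sought in the second problem of
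\cite{BW}, though our group $\pi$ is infinite.

Here are some questions that our arguments leave open.
\begin{enumerate}
\item Does Theorem \ref{main}(a) hold in $K_0(B\pi)$ when $X$ and $Y$
are K\"ahler, or when $\pi$ is torsion free?
\item For K\"ahler manifolds, is an isomorphism on the unreduced $L^2$
Dolbeault cohomology of the covers, or on their singular cohomology,
enough to give the conclusion of Theorem \ref{main}(a) for all groups?
\item Does Theorem \ref{main}(b) hold for rational classes which have no
integral multiple?
\end{enumerate}

\begin{thebibliography}{CMSS}

\bibitem[BFQ]{BFQ} P. Baum, W. Fulton and G. Quart,
Lefschetz--Riemann--Roch for singular varieties, Acta Math. 143 (1979),
193--211.

\bibitem[Be]{Be} A. Beauville, Vari\'et\'es k\"ahleriennes dont la
premi\`ere classe de Chern est nulle, J. Differential Geom. 18 (1983),
755--782.

\bibitem[BP]{BP} F. Bei and P. Piazza, A note on higher Todd genera of
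complex manifolds, arXiv:2003.02041.

\bibitem[BW]{BW} J. Block and S. Weinberger, Higher Todd classes and
holomorphic group actions, Pure Appl. Math. Q. 2 (2006), 1237--1253.

\bibitem[BL]{BL} L. Borisov and A. Libgober, Higher elliptic genera,
Math. Res. Lett. 15 (2008), 511--520.

\bibitem[BSY]{BSY} J.-P. Brasselet, J. Sch\"urmann and S. Yokura,
Hirzebruch classes and motivic Chern classes for singular spaces,
J. Topol. Anal. 2 (2010), 1--55.

\bibitem[Bu]{Bu} D. Burns, On rational singularities in dimensions
$>2$, Math. Ann. 211 (1974), 237--244.

\bibitem[CMSS]{CMSS} S. Cappell, L. Maxim, J. Sch\"urmann and
J. Shaneson, Equivariant characteristic classes of singular complex
algebraic varieties, Comm. Pure Appl. Math. 65 (2012), 1722--1769.

\bibitem[CM]{CM} A. Connes and H. Moscovici, Cyclic cohomology, the
Novikov conjecture and hyperbolic groups, Topology 29 (1990), 345--388.

\bibitem[CT]{CT} G. Corti\~nas and G. Tartaglia, Operator ideals and
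assembly maps in $K$-theory, Proc. Amer. Math. Soc. 142 (2014),
1089--1099.

\bibitem[FN]{FN} Y. Fujimoto and N. Nakayama, Compact complex surfaces
admitting non-trivial surjective endomorphisms, Tohoku Math. J. 57
(2005), 395--426.

\bibitem[Hi]{Hi} M. Hilsum, Une preuve analytique de la conjecture de
J. Rosenberg, preprint, hal-01841905.

\bibitem[In]{In} M. Inoue, On surfaces of class $\mathrm{VII}_0$,
Invent. Math. 24 (1974), 269--310.

\bibitem[KV]{KV} R. Kiehl and J.-L. Verdier, Ein einfacher Beweis des
Koh\"arenzsatzes von Grauert, Math. Ann. 195 (1971), 24--50.

\bibitem[Le]{Le} R. N. Levy, The Riemann--Roch theorem for complex
spaces, Acta Math. 158 (1987), 149--188.

\bibitem[Mo]{Mo} B. Moonen, Das Lefschetz--Riemann--Roch-Theorem f\"ur
singul\"are Variet\"aten, Bonner Math. Schriften 106, 1978.

\bibitem[OA]{OA} OpenAI, A surface counterexample to Shafarevich
holomorphic convexity, preprint, 2026, github.com/openai/math.

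\bibitem[Ro]{Ro} J. Rosenberg, An analogue of the Novikov conjecture in
complex algebraic geometry, Trans. Amer. Math. Soc. 360 (2008),
383--394.

\bibitem[Tr]{Tr} F. Tr\`eves, {\em Topological vector spaces,
distributions and kernels}, Academic Press, 1967.

\bibitem[Ue]{Ue} K. Ueno, {\em Classification theory of algebraic
varieties and compact complex spaces}, Lecture Notes in Math. 439,
Springer, 1975.

\bibitem[Wa]{Wa} C. T. C. Wall, Geometric structures on compact complex
analytic surfaces, Topology 25 (1986), 119--153.

\bibitem[Yu]{Yu} G. Yu, The Novikov conjecture for algebraic $K$-theory
of the group algebra over the ring of Schatten class operators,
Adv. Math. 307 (2017), 727--753.

\bibitem[Za]{Za} A. E. Zalesskii, On a problem of Kaplansky, Soviet
Math. Dokl. 13 (1972), 449--452.

\end{thebibliography}
\end{document}
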